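# The Balmer spectrum of motives of quadrics and flag varieties over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Balmer spectrum of the category of mod $p$ Voevodsky motives generated by twisted flag varieties, over any field of characteristic different from $p$. This includes the category generated by quadrics. Apart from the étale and real points, the spectrum is a disjoint union of cohomological spectra of profinite group schemes, one for each splitting type. For quadrics these pieces are spectra of polynomial rings. We show that the motive of the Tits building is invertible, and that its ring of sections determines how the pieces are glued.

## 1. Introduction

Fix a prime $p$ and a field $k$ of characteristic $\ne p$. Motives and Chow groups $\mathrm{Ch}$ have coefficients in $\mathbb F_p$, and $A\{i\}=A(i)[2i]$. Passing to the perfect closure does not change $\mathrm{DM}(k)$, so we take $k$ perfect.

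### 1.1 Previous results

Motivic tensor-triangular geometry aims to classify the thick tensor ideals of $\mathrm{DM}_{gm}(k)$ and of its natural subcategories, that is, to compute their Balmer spectra. The following is known.

- Balmer and Gallauer [BG1, BG2] computed the spectrum of Artin motives over any field.
- Schemeil and Sparks [SS] computed the spectra of Tate and Artin–Tate motives over any field. This extends work of Gallauer and of Balmer–Gallauer over algebraically closed and real closed fields.
- Schemeil [Sc] treated the thick tensor subcategory $\mathrm{DQM}(k)$ generated by twists of motives of quadrics, for $k$ real closed. His proof uses the fact that real quadrics decompose into Rost motives.
- Over general fields, conservative families of functors were found by Bachmann [Ba] for quadrics, and by De Clercq and Tanania [DT] for flag varieties of inner type. They are related to Vishik's isotropic points [V2], and they detect only closed points.

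We treat all quadrics, and all flag varieties of inner or outer type, over every field.

### 1.2 The categories

A *datum* $D=(G,L)$ is a finite Galois extension $L/k$ together with an adjoint semisimple $k$-group $G$ that is of inner type over $L$. As a normalisation we require $R_{L/k}\mathrm{PGL}_2$ to be a direct factor of $G$. The *varieties of $D$* are the varieties of parabolic subgroups of a given type in $G_{k'}$, for $k\subseteq k'\subseteq L$, regarded over $k$.

Let $\mathcal A_D$ be the category of summands of finite sums of twists $M(X)\{i\}$ of their Chow motives. Let $\mathcal K_D\subseteq \mathrm{DM}_{gm}(k)$ be the thick subcategory it generates. Both are rigid tensor categories, by Lemma 1.

Fix a family of data, directed under inclusion of the $\mathcal A_D$, and put $\mathcal A=\bigcup\mathcal A_D$ and $\mathcal K=\bigcup\mathcal K_D$. The main examples are a single $\mathcal K_D$, the category $\mathrm{DQM}(k)$ (see §8), and the category $\mathrm{DFM}(k)$ generated by all flag varieties.

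Let $\tau$ generate $H^{0,p-1}(k)$, and for $p=2$ let $\rho=\{-1\}$. Put
$$C=\operatorname{cone}(\tau)\ \ (p\text{ odd}),\qquad C=\operatorname{cone}(\tau)\otimes\operatorname{cone}(\rho)\ \ (p=2).$$
Write $\operatorname{Spc}\mathcal K=Z\sqcup U$ with $Z=\operatorname{supp}C$.

By [SS, Corollaries B and E and §1.3], the open set $U$ is the same for Tate motives as for $\mathrm{DM}_{gm}(k)$. By (T1) below it is then the same for $\mathcal K$. It consists of the étale point $e$ and, if $p=2$, two points $r_\alpha,r'_\alpha$ for each ordering $\alpha$ of $k$. These two come from the real closure $k_\alpha$. The class $\rho$ is invertible at both, and $\tau$ is invertible at $r_\alpha$ only.

The problem is therefore to determine $Z$ and the way $U$ is attached to it.

### 1.3 Results

A field is *$p$-special* if all its finite extensions have $p$-power degree. For a $p$-special extension $E/k$ and $A\in\mathcal A$, let $\omega_E(A)$ be the graded space of cycles on $A_E$ modulo numerical equivalence. This is a tensor functor.

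Let $W_E$ be the $\mathbb F_p$-group scheme of tensor automorphisms of $\omega_E$ that act trivially on $\omega_E(\mathbb 1\{1\})$. They need not preserve the grading. The ring $H^*(W_E)=H^*(W_E,\mathbb F_p)$ is graded by degree and by weight. The weight complex gives a tensor functor
$$\Psi_E:\mathcal K\to K^b(\mathcal A)\to D^b(\operatorname{rep}W_E).$$

The superscript $h$ in $\operatorname{Spec}^h$ and $\operatorname{Proj}^h$ means primes that are homogeneous for all gradings present. For $\mathfrak q\in\operatorname{Spec}^hH^*(W_E)$ put
$$\mathcal P(E,\mathfrak q)=\{A\in\mathcal K:\operatorname{Ext}^*_{W_E}(\Psi_EA,\Psi_EA)_{\mathfrak q}=0\}.$$
Let $\mathfrak m_E=\mathcal P(E,H^{>0})=\ker\Psi_E$. Two $p$-special fields have the same *splitting type* if the same varieties of our data have rational points over them.

**Theorem A (points).**

1. Let $E$ run over representatives of the splitting types. Then
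$$\bigsqcup_E\operatorname{Spec}^hH^*(W_E)\longrightarrow Z,\qquad \mathfrak q\mapsto\mathcal P(E,\mathfrak q),$$
is a bijection. The closed points of $\operatorname{Spc}\mathcal K$ are exactly the $\mathfrak m_E$.
2. For a single datum, the splitting types form a finite poset $\Theta$ of Tits indices, and each $W_E$ is finite. If $X$ is the variety of $D$ attached to the index of $E$ (§2), then
$$\mathcal O(W_E)=\mathrm{Ch}^*_{num}(X_E)\big/\big(\mathrm{Ch}^{>0}(X)\big).$$

For Artin motives, $W_E$ is a Weyl group $N(H)/H$, as in [BG1]. For $L=k$ and $E=\bar k$, the formula gives the algebra of the $J$-invariant, whose Hopf structure is due to Petrov and Semenov [PS].

Let $\bar{\mathcal A}_D$ be $\mathcal A_D$ modulo the morphisms that vanish over $\bar k$. Its morphism groups are finite groups of rational cycles. Let $\mathrm{St}\in\mathcal K_D$ be the reduced motive of the Tits building of $G$ (§4). Put $\mathbb L=\mathrm{St}^{\otimes2}$ and
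$$R_D=\bigoplus_{n\ge0}\ \bigoplus_{a,b\in\mathbb Z}\operatorname{Hom}_{K^b(\bar{\mathcal A}_D)}(\mathbb 1\{a\}[b],\mathbb L^{\otimes n}).$$
We take $\operatorname{Proj}^h$ with respect to $n$.

**Theorem B (topology).**

1. The motive $\mathrm{St}$ is invertible. The ring $R_D$ is finite over the subring generated by explicit sections $x_\theta$ of $\mathbb L$, for $\theta\in\Theta$. For $\mathcal K=\mathcal K_D$ there is a homeomorphism
$$Z\cong\operatorname{Proj}^hR_D.$$
It identifies the piece indexed by $\theta$ in Theorem A, as a space, with the locus where $x_\theta\neq0$ and $x_{\theta'}=0$ for all $\theta'\not\le\theta$. For general $\mathcal K$, we have $Z\cong\varprojlim_D\operatorname{Proj}^hR_D$.
2. We have $\overline{\{e\}}\cap Z=\{\mathfrak m_{\bar k}\}$ and $\overline{\{r'_\alpha\}}\cap Z=\{\mathfrak m_{k_\alpha}\}$. For $p=2$ we have $\mathrm{DFM}(k_\alpha)=\mathrm{DQM}(k_\alpha)$, and $\overline{\{r_\alpha\}}$ is the image of Schemeil's space $\operatorname{Spc}\mathrm{DQM}(k_\alpha)$.
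3. A subset $Y\subseteq\operatorname{Spc}\mathcal K$ is closed if and only if $Y\cap Z$ is closed, $Y\cap U$ is closed in $U$, and $Y$ contains the closure of each point of $Y\cap U$.

**Theorem C (quadrics).** Let $p=2$ and $\mathcal K=\mathrm{DQM}(k)$. The splitting types are the Witt index functions $\sigma:q\mapsto i_W(q_E)$ of the field extensions $E/k$. For each of them, $H^*(W_\sigma)$ is the polynomial ring on $V_\sigma=\operatorname{Hom}(W_\sigma,\mathbb G_a)$. Hence
$$\operatorname{Spc}\mathrm{DQM}(k)=U\ \sqcup\ \bigsqcup_\sigma\operatorname{Spec}^h\operatorname{Sym}(V_\sigma).$$
The space $V_\sigma\subset\mathcal O(W_\sigma)$ is spanned by the $2^j$-th powers of explicit functions $e_m(q)$ of weight $m$, where $\dim q-2\sigma(q)\le m<\dim q-\sigma(q)$.

The splitting types and the groups $W_E$ are arithmetic invariants of $k$, just as the Galois group is in the Artin case. We do not treat integral coefficients or the whole of $\mathrm{DM}_{gm}(k)$.

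### 1.4 Tools and sources of ideas

We use the following results.

- **(T1)** A tensor triangulated functor out of a rigid category is surjective on spectra if it detects tensor nilpotence of morphisms [B2, Theorem 1.3].
- **(T2)** $\operatorname{Spc}$ turns filtered unions into inverse limits.
- **(T3)** For a finite group scheme $W$, the natural comparison map identifies $\operatorname{Spc}D^b(\operatorname{rep}W)$ with the space of degree-homogeneous primes $\mathfrak q$ of $H^*(W)$. Here $\mathfrak q$ corresponds to $\{A:\operatorname{Ext}^*(A,A)_{\mathfrak q}=0\}$ [FP, BIKP, B1].
- **(T4)** $\mathcal K_D$ has a bounded weight structure with heart $\mathcal A_D$. The weight complex functor is conservative, and is an exact symmetric monoidal functor of stable $\infty$-categories [Bo, Ao].

The shape of the answer is modelled on [BG1]. Gómez and Miller [GM] described the spectrum of permutation modules as the Proj of a single twisted ring, and Lemma 6 is a case of their finiteness criterion. The functors $\omega_E$ are versions of those in [Ba, DT], and Lemma 3 refines the conservativity results there. Proving nilpotence on a fixed object by weight estimates is the method of Sparks and Schemeil; see [Sc].

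## 2. Tits indices and fibre functors

In §§2–5 we fix one datum and drop the subscript $D$. The group $\Gamma=\mathrm{Gal}(L/k)$ acts on the set $\Delta$ of vertices of the Dynkin diagram. The factor $R_{L/k}\mathrm{PGL}_2$ gives a free orbit $\Delta_0$. Types of parabolic subgroups are subsets of $\Delta$, with $G$ of type $\emptyset$ and Borel subgroups of type $\Delta$.

For $H\le\Gamma$ and an $H$-stable subset $I\subseteq\Delta$, let $X_{I,H}$ be the $L^H$-variety of parabolics of type $I$, regarded over $k$. We consider pairs $(I,H)$ up to conjugacy. Write $(I,H)\le(I',H')$ if, after conjugation, $I\subseteq I'$ and $H\supseteq H'$.

Let $E$ be $p$-special, and embed $L$ in $\bar E$. Let $H_E\le\Gamma$ be the image of the Galois group of $E$. Let $I_E\supseteq\Delta_0$ be the type of a minimal parabolic $P_0\subseteq G_E$. The *index* of $E$ is $\theta(E)=(I_E,H_E)$. By Borel–Tits theory,
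$$X_{I,H}(E)\ne\emptyset\iff (I,H)\le\theta(E).$$
So splitting types are the same as indices.

Let $\Theta$ be the finite poset of indices. Its largest element is $\theta(\bar k)$. For $\theta=(I,H)\in\Theta$ put
$$M_\theta=M(X_\theta),\qquad d_\theta=\dim X_\theta,\qquad r_\theta=|H\backslash I|.$$
Since $I\supseteq\Delta_0$, the function $r_\theta$ is strictly increasing on $\Theta$.

**Lemma 1.**

(a) Each $M(X_{I,H})$ is a summand of $M_\theta$ for some index $\theta\ge(I,H)$.

(b) Let $X=X_{I,H}$ and $Y$ be varieties of $D$. Then $X\times Y$ is stratified by the Galois orbits $S$ of geometric $G$-orbits. Each $S$ has a flat $X$-morphism, with affine spaces as fibres, to some $X_S=X_{I',H'}$ with $I'\supseteq I$ and $H'\subseteq H$. Consequently $M(X\times Y)$ is a sum of twists of the $M(X_S)$, and likewise for the fibres over a point of $X$.

*Proof.* (a) Let $E$ be a maximal prime-to-$p$ algebraic extension of $k(X_{I,H})$. The generic point gives a parabolic of $G_E$. A minimal parabolic inside it lifts the generic point to $X_{\theta(E)}$ over an extension of degree prime to $p$. The closure of this lift, divided by its degree, splits $M_{\theta(E)}\to M(X_{I,H})$.

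(b) This is the decomposition of Chernousov and Merkurjev [CM]. The group $H'$ is the stabiliser of a geometric orbit, and the morphism is $(P,Q)\mapsto(P\cap Q)R_u(P)$. The decomposition of motives follows from [EKM, Theorem 66.2]. ∎

Thus $\mathcal A$ is a rigid tensor category. For an upward closed subset $\Omega\subseteq\Theta$, let $\mathcal I_\Omega$ consist of the morphisms factoring through sums of twists of the $M_\theta$, $\theta\in\Omega$. By Lemma 1 it is a tensor ideal. We use notation such as $\mathcal I_{>\theta}$ in the obvious way.

Put $\operatorname{Hom}^*(A,B)=\bigoplus_i\operatorname{Hom}(A\{i\},B)$. The ring $\mathrm{Ch}^*(X_\theta)$ acts on $\operatorname{Hom}^*(M_\theta,A)$, naturally in $A$. Let $\mathfrak n=\mathrm{Ch}^{>0}(X_\theta)$.

**Lemma 2.** Let $\theta=\theta(E)$, and let $\eta\in X_\theta(E)$ be the point $P_0$.

(a) $\omega_E$ is a symmetric tensor functor to graded vector spaces. The closures of the $P_0$-orbits of $E$-points of $Y$ form a basis of $\omega_E(M(Y))$.

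(b) The map $\operatorname{Hom}^*(M_\theta,A)\to\omega_E(A)$, $a\mapsto a_*[\eta]$, is onto. Its kernel is
$$\mathfrak n\operatorname{Hom}^*(M_\theta,A)+\mathcal I_{>\theta}.$$

(c) The functor $\omega_\theta:=\omega_E$ depends only on $\theta$. Let $\mathcal N_\theta$ be its kernel on morphisms. Then $\mathcal N_{\theta'}\subseteq\mathcal N_\theta$ for $\theta'\ge\theta$.

(d) We have $\mathcal N_\theta^{d_\theta+1}\circ\mathcal I_{\ge\theta}\subseteq\mathcal I_{>\theta}$. Some power of $\mathcal N_\theta$ lies in $\mathcal I_{\not\le\theta}$.

*Proof.* Apply Lemma 1(b) with $X=X_\theta$. Call a stratum $S$ *principal* if $X_S=X$.

If $S$ is not principal, then $X_S(E)=\emptyset$. All closed points of the fibre of $X_S$ over $\eta$ then have degree divisible by $p$, so the motive of this fibre is numerically zero. If $S$ is principal, then $S_\eta$ is the orbit of an $E$-point and contributes one Tate motive. Hence $M(Y_E)$ is numerically a sum of Tate motives, with the stated basis. This proves (a).

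By the same decomposition, $\mathrm{Ch}(X\times Y)$ is the direct sum of two parts. The first is the free $\mathrm{Ch}(X)$-module on the classes $[\bar S]$ of principal strata. The second comes from the other strata and lies in $\mathcal I_{>\theta}$. By homogeneity, $[\bar S]$ restricts to $[\overline{S_\eta}]$ over $\eta$. This proves (b).

For $a\in\operatorname{Hom}^*(M_\theta,A)$ and $b\in\operatorname{Hom}^*(M_\theta,A^\vee)$, the diagonal of $X$ defines a pairing $\langle a,b\rangle\in\mathrm{Ch}^*(X)$. Its constant term equals $\langle a_*[\eta'],b_*[\eta']\rangle$ for every field-valued point $\eta'$ of $X$. By (b), $\omega_E(A)$ is the quotient of $\operatorname{Hom}^*(M_\theta,A)$ by the radical of the constant-term pairing. So it depends only on $\theta$.

If $\omega_\theta(f)\ne0$, then some $\langle fa,b\rangle$ has nonzero constant term. Evaluating at a point over a field of index $\theta'\ge\theta$ gives $\omega_{\theta'}(f)\neq0$. This proves (c).

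By (b), composing a map out of $M_\theta$ with a morphism of $\mathcal N_\theta$ raises its $\mathfrak n$-adic filtration, modulo $\mathcal I_{>\theta}$. Since $\mathfrak n^{d_\theta+1}=0$, the first claim of (d) follows. For the second, apply the first to the indices $\theta'\le\theta$ in increasing order, using $\mathcal N_\theta\subseteq\mathcal N_{\theta'}$. ∎

In particular, $\mathcal N=\mathcal N_{\theta(\bar k)}$ is nilpotent, which is a form of Rost nilpotence. Every $\omega_\theta$ factors through $\bar{\mathcal A}=\mathcal A/\mathcal N$.

A *module* will mean a contravariant additive functor from $\mathcal A$ (or $\bar{\mathcal A}$) to vector spaces. Complexes of motives are indexed homologically.

**Lemma 3.** Let $\Omega$ be upward closed and $A\in K^b(\mathcal A)$. Suppose $H_i(\omega_\theta A)=0$ for all $i<n$ and all $\theta\notin\Omega$. Then, over the idempotent completion of $\mathcal A/\mathcal I_\Omega$, the complex $A$ is homotopy equivalent to one in degrees $\ge n$. In particular the $\omega_\theta$ are jointly conservative on $K^b(\mathcal A)$. The same holds for $\bar{\mathcal A}$.

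*Proof.* Let $d:A_1\to A_0$ be onto under all $\omega_\theta$ with $\theta\notin\Omega$. It suffices to show that $d$ splits modulo $\mathcal I_\Omega$, since we can then cancel lowest terms one at a time.

Consider the module
$$N=\operatorname{Hom}^*(-,A_0)/(d\operatorname{Hom}^*(-,A_1)+\mathcal I_\Omega).$$
It vanishes on $M_\theta$ for $\theta\in\Omega$. Let $\theta\notin\Omega$, and suppose $N$ vanishes on $M_{\theta'}$ for all $\theta'>\theta$. Lemma 2(b) gives $N(M_\theta)=\mathfrak nN(M_\theta)$, so $N(M_\theta)=0$. By descending induction $N=0$, so the identity of $A_0$ lifts. ∎

## 3. The finite group schemes

**Proposition 4.** The group scheme $W_\theta=W_E$ is finite, with coordinate ring as in Theorem A(2). The $W_\theta$-module $\omega_\theta(M_\theta)$ is free, and for all $A$,
$$\operatorname{Hom}^*_{\mathcal A/\mathcal N_\theta}(M_\theta,A)\xrightarrow{\ \sim\ }\operatorname{Hom}_{W_\theta}(\omega_\theta M_\theta,\omega_\theta A).$$

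*Proof.* Let $\mathcal B$ be $\mathcal A/\mathcal N_\theta$ with morphism groups $\operatorname{Hom}^*$. The functor $\omega=\omega_\theta$ is faithful on $\mathcal B$. By Lemma 1(a), $\mathcal B$ is Morita equivalent to a finite-dimensional algebra.

Put $\tilde\omega=\operatorname{Hom}_{\mathcal B}(M_\theta,-)$ and $O=\tilde\omega(\mathbb 1)$. The ring $O$ is a local Artinian quotient of $\mathrm{Ch}^*(X_\theta)$. Lemma 2(b) says that $\omega=\tilde\omega\otimes_O\mathbb F_p$.

*Step 1: $\tilde\omega(A)$ is free over $O$.* Lift dual bases of $\omega(A)$ and $\omega(A^\vee)$ to elements $a_i$ and $b_j$. The $a_i$ generate by Nakayama's lemma. They are independent because the matrix $(\langle a_i,b_j\rangle)$ is invertible over $O$. It follows that $\tilde\omega$ is a symmetric tensor functor to free $O$-modules.

*Step 2: each $\tilde\omega(f)$ has free cokernel.* Let $r$ be the rank of $\omega(f)$. The morphism
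$$\sum_{\pi\in\mathfrak S_{r+1}}\operatorname{sgn}(\pi)\,\pi\circ f^{\otimes(r+1)}$$
is killed by $\omega$, so it is zero in $\mathcal B$. Applying $\tilde\omega$ shows that all $(r+1)$-minors of $\tilde\omega(f)$ vanish. Some $r$-minor is a unit, so the cokernel is free.

*Step 3: $\omega$ is a projective functor.* Resolve a finitely generated contravariant $\mathcal B$-module by representables $\operatorname{Hom}(-,A_\bullet)$. Then $\tilde\omega(A_\bullet)$ is a free resolution of an $O$-module that is free by Step 2. So it splits, and $\omega(A_\bullet)$ is exact in positive degrees. Thus $\omega$ is flat. Being finite-dimensional, it is projective.

The $\mathfrak n$-adic filtration of $\tilde\omega$ has sums of copies of $\omega$ as quotients. By Step 3, $\tilde\omega\cong\omega^{\oplus\dim O}$.

Put $\Lambda=\operatorname{End}(\omega)$. By the usual Tannakian coend construction, $\Lambda$ is the linear dual of $\mathcal O(W_\theta)$. By Yoneda,
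$$\omega(M_\theta)=\operatorname{Nat}(\tilde\omega,\omega)\cong\Lambda^{\oplus\dim O}.$$
So $W_\theta$ is finite and $\omega(M_\theta)$ is free. The evaluation map $F(A)\to\operatorname{Hom}_\Lambda(\operatorname{Nat}(F,\omega),\omega A)$ is bijective for $F=\omega$. Hence it is bijective for $F=\tilde\omega$, which is the stated isomorphism.

Finally, $\omega=\tilde\omega/\mathfrak n\tilde\omega$ shows that $\lambda\mapsto\lambda[\eta]$ identifies $\Lambda$ with the part of $\omega(M_\theta)$ killed by $\mathfrak n$. Dualising gives the formula for $\mathcal O(W_\theta)$. It respects products, because $W_\theta$ acts on $\mathrm{Ch}^*_{num}(X_{\theta,E})$ by ring automorphisms and evaluation at $\eta$ is multiplicative. ∎

This proves Theorem A(2).

## 4. The Steinberg motive

Let $B_n$ be the $k$-scheme of chains $G\supsetneq P_1\supsetneq\dots\supsetneq P_n$ of parabolic subgroups. Omitting a member of the chain makes $B_\bullet$ a semisimplicial scheme augmented over $B_0=\operatorname{Spec}k$. Let $\mathrm{St}\in\mathcal K_D$ be the cofibre of the augmentation on motives. Its weight complex is
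$$\cdots\to M(B_2)\to M(B_1)\to\mathbb 1 .$$
The geometric components of $B_n$ are indexed by chains of types $\emptyset\ne I_1\subsetneq\dots\subsetneq I_n$. The component of such a chain is the variety of parabolics of type $I_n$.

Let $(I,H)$ represent $\theta\in\Theta$, and let $O_1,\dots,O_r$ be the $H$-orbits in $I$. Consider the signed sum of fundamental cycles of components
$$z_{I,H}=\sum_{\pi\in\mathfrak S_r}\operatorname{sgn}(\pi)\,[\,O_{\pi1}\subset O_{\pi1}\cup O_{\pi2}\subset\dots\subset I\,].$$
Its boundary vanishes: the last face lowers dimension, and the other faces cancel in pairs.

The cycle $z_{I,H}$ is well defined up to sign. So the sum of the cycles $z_{I,H}\times z_{I,H}$, over all pairs representing $\theta$, is Galois invariant. It defines a morphism in $K^b(\mathcal A)$,
$$x_\theta:\mathbb 1\{2d_\theta\}[2r_\theta]\longrightarrow\mathbb L.$$

**Proposition 5.** We have $\omega_\theta(\mathrm{St})\simeq\mathbb F_p\{d_\theta\}[r_\theta]$, and $\omega_\theta(x_\theta)$ is a quasi-isomorphism. The chain map $\omega_\theta(x_{\theta'})$ is zero unless $\theta'\le\theta$. Consequently $\mathrm{St}$ is invertible and $\bigotimes_\theta\operatorname{cone}(x_\theta)=0$.

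*Proof.* We adapt the proof of the Solomon–Tits theorem. Let $\theta=\theta(E)$. The orbits $O_1,\dots,O_r$ of $H_E$ on $I_E$ are the relative simple roots of $G_E$. Only the components with an $E$-point contribute to $\omega_E(\mathrm{St})$. They correspond to chains $\emptyset=J_0\subsetneq J_1\subsetneq\dots\subsetneq J_n\subseteq\{1,\dots,r\}$.

By Lemma 2(a) and the relative Bruhat decomposition, such a component contributes a basis of Schubert classes $[w]$. Here $w$ runs over the elements of the relative Weyl group whose right descent set $\mathrm{Des}(w)$ lies in $J_n$. Projection to type $J\subset J_n$ is an isomorphism on the cell of $w$ if $\mathrm{Des}(w)\subseteq J$, and lowers its dimension otherwise. So it sends $[w]$ to $[w]$ or to $0$, respectively.

The complex therefore splits as a sum over $w$. The $w$-summand is the barycentric subdivision of the augmented chain complex of the simplex on $\{1,\dots,r\}$, modulo the faces not containing $\mathrm{Des}(w)$. It is acyclic unless $\mathrm{Des}(w)=\{1,\dots,r\}$, that is, unless $w$ is the longest element. In that case its homology is spanned by $z_{I_E,H_E}$.

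Suppose a component occurring in $z_{I,H}$ has an $E$-point. Then $I\subseteq I_E$, and $H_E$ stabilises each $H$-orbit in $\Delta_0$, so $H_E\subseteq H$. This gives the vanishing statement. It also shows that only the term $z_{I_E,H_E}\times z_{I_E,H_E}$ survives in $\omega_\theta(x_\theta)$.

The last sentence follows from Lemma 3 and (T4). For invertibility, apply them to the coevaluation map of $\mathrm{St}$. ∎

Let $R=R_D$. Let $D'$ be a datum with $\mathcal A_{D'}\supseteq\mathcal A_D$. For $A\in K^b(\bar{\mathcal A}_{D'})$ define the $R$-module
$$R(A)=\bigoplus_{n\ge0}R_n(A),\qquad R_n(A)=\bigoplus_{a,b}\operatorname{Hom}(\mathbb 1\{a\}[b],A\otimes\mathbb L^{\otimes n}).$$
We view a homogeneous $s\in R$ as a map from an invertible object to $\mathbb 1$, and write $A/s=A\otimes\operatorname{cone}(s)$.

**Lemma 6.** $R(A)$ is a finite module over $\mathbb F_p[x_\theta:\theta\in\Theta]$.

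*Proof.* Let $x$ be one of the $x_\theta$. The space $R_0(A)$ is finite-dimensional, and $R(A)/xR(A)$ embeds in $R(A/x)$ in degrees $n\ge1$. By the graded Nakayama lemma, $R(A)$ is finite if $R(A/x)$ is. After coning off all the $x_\theta$ the object is zero, by Proposition 5. Now use descending induction. ∎

## 5. The spectrum of $K^b(\bar{\mathcal A})$

In this section, modules and ideals are taken over $\bar{\mathcal A}$.

### 5.1 A nilpotence theorem

Let $N$ be a module, or a bounded below cochain complex of modules. For $A\in K^b(\bar{\mathcal A})$, write $h^i(A,N)$ for the cohomology of the total complex $N(A)$.

For a tensor ideal $\mathcal J$, let $\mathbb 1/\mathcal J$ be the module $\operatorname{Hom}(-,\mathbb 1)/\mathcal J$. Then $h^i(A,\mathbb 1/\mathcal J)$ is the group of maps $A\to\mathbb 1[i]$ in $K^b(\bar{\mathcal A}/\mathcal J)$.

Choose a graded injective resolution $J^\bullet$ of the trivial $W_\theta$-module. Let $\mathcal E_\theta(A)$ be the complex of weight-preserving $W_\theta$-maps $\omega_\theta A\to J^\bullet$. Then $h^*(A,\mathcal E_\theta)$ is the weight zero part of $\operatorname{Ext}^*_{W_\theta}(\Psi_\theta A,\mathbb F_p)$. Form the triangle
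$$\mathbb 1/\mathcal N_\theta\to\mathcal E_\theta\to\mathcal Q_\theta. \tag{1}$$

The cohomology modules of $\mathcal Q_\theta$ lie in degrees $\ge0$. They vanish on twists of $M_\theta$ by Proposition 4. They vanish on twists of $M_{\theta'}$ for $\theta'\not\le\theta$, since $\omega_\theta(M_{\theta'})=0$. Thus
$$\mathcal I_{\not<\theta}\ \text{ kills the cohomology modules of }\mathcal Q_\theta. \tag{2}$$

**Proposition 7.** The functors $\Psi_\theta:K^b(\bar{\mathcal A})\to D^b(\operatorname{rep}W_\theta)$ jointly detect tensor nilpotence.

*Proof.* By duality it suffices to treat $f:A\to\mathbb 1$ with $\Psi_\theta(f)=0$ for all $\theta$. Call $N$ *$f$-null* if $\operatorname{colim}_nh^*(A^{\otimes n},N)=0$, where the transition maps are induced by $f$. This property satisfies two-out-of-three in triangles. It holds for a bounded below complex if it holds for its cohomology modules.

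If $\mathbb 1/\mathcal J$ is $f$-null, then $f$ is tensor nilpotent in $K^b(\bar{\mathcal A}/\mathcal J)$. In that case every module killed by $\mathcal J$, and hence every module killed by a power of $\mathcal J$, is $f$-null.

We show by descending induction that $\mathbb 1/\mathcal I_\Omega$ is $f$-null for every upward closed $\Omega$. The case $\Omega=\Theta$ is trivial, and the case $\Omega=\emptyset$ is the proposition.

Assume the claim for $\Omega$, and let $\theta$ be minimal in $\Omega$. Then $\mathcal I_\Omega\subseteq\mathcal I_{\not<\theta}$, so $\mathcal Q_\theta$ is $f$-null by (2). So is $\mathcal E_\theta$, because $\Psi_\theta(f)=0$. By (1), $\mathbb 1/\mathcal N_\theta$ is $f$-null.

The kernel of $\mathbb 1/(\mathcal I_\Omega\cap\mathcal N_\theta)\to\mathbb 1/\mathcal N_\theta$ is killed by $\mathcal I_\Omega$. Hence $\mathbb 1/(\mathcal I_\Omega\cap\mathcal N_\theta)$ is $f$-null. By Lemma 2(d), a power of $\mathcal I_\Omega\cap\mathcal N_\theta$ lies in $\mathcal I_{\Omega\setminus\{\theta\}}$. This proves the claim for $\Omega\setminus\{\theta\}$. ∎

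### 5.2 Lifting cohomology classes

Let $\mathcal C$ be $K^b(\bar{\mathcal A})$ or $\mathcal K_D$, regarded as a stable $\infty$-category. The weight heart generates the connective part of a $t$-structure on $\operatorname{Ind}\mathcal C$, compatible with $\otimes$. Its heart is the category of modules, and $\pi_iN=\operatorname{Hom}(-[i],N)$.

Call $N$ *bounded* if it has only finitely many nonzero $\pi_i$. Tensoring with an object of $\mathcal C$ preserves boundedness. Write $N_{\le n}$ and $N_{>n}$ for the truncations.

Let $t:\mathcal C\to K^b(\mathcal A/\mathcal J)$ be the weight complex modulo a tensor ideal $\mathcal J\supseteq\mathcal N$. The right adjoint of $t$ on Ind-categories sends the unit to $\mathbb 1/\mathcal J$, which is therefore a commutative algebra in the heart. For $A,B\in\mathcal C$,
$$\operatorname{Hom}(A,B\otimes\mathbb 1/\mathcal J)=\operatorname{Hom}(tA,tB). \tag{3}$$

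**Lemma 8.** Let $S\to\mathcal O$ be a map of connective commutative algebras in $\operatorname{Ind}\mathcal C$, with $\mathcal O$ in the heart. Assume $\pi_0S\to\mathcal O$ is onto with nilpotent kernel. Let $T$ be the square of an invertible object, and let $s:T\to\mathcal O$. For every $n$, some power of $s$ lifts to $S_{\le n}$.

*Proof.* The map $S_{\le n}\to\mathcal O$ is a finite composite of square-zero extensions [Lu, §7.4.1]. The obstruction to lifting along one of them is a derivation $\partial$. The symmetry of $T\otimes T$ is the identity, so $\partial(s^p)=ps^{p-1}\partial s=0$. Repeat at each stage. ∎

Since $\Psi_\theta(x_\theta)$ is an isomorphism, there is a ring homomorphism
$$\psi_\theta:R\to H^*(W_\theta),\qquad s\mapsto\Psi_\theta(s)/\Psi_\theta(x_\theta)^n\quad(s\in R_n).$$
It factors through the ring $R(\mathbb 1/\mathcal N_\theta)$.

**Proposition 9.** Every bihomogeneous $y\in H^*(W_\theta)$ has a power of the form $\psi_\theta(s)$ with $s\in R$ homogeneous.

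*Proof.* *Step 1: lifting modulo $\mathcal N_\theta$.* Put $T=\mathbb L^{-1}\{2d_\theta\}[2r_\theta]$. For $\theta'<\theta$, the homology of $\omega_{\theta'}(T)$ lies in degree $2r_\theta-2r_{\theta'}\ge2$. By Lemma 3 and (2),
$$h^i(T^{\otimes m}\{a\},\mathcal Q_\theta)=0\quad\text{for } i<2m .$$
Taking $m$ large, (1) shows that $y$ comes from a homogeneous element $s_0\in R(\mathbb 1/\mathcal N_\theta)$.

*Step 2: an Artin–Rees argument.* Let $x_1,\dots,x_l$ be the sections $x_{\theta'}$ with $\theta'\not\le\theta$. For exponents $c_i\ge1$ put $K'=\bigotimes\mathbb 1/x_i^{c_i}$ and $K=\bigotimes\mathbb 1/x_i$. The $x_i$ vanish modulo $\mathcal N_\theta$, so there are maps under $\mathbb 1$,
$$K'\to K\to\mathbb 1/\mathcal N_\theta.$$

The functor $R'(-)=R(-)[x_\theta^{-1}]$ is homological, and its values on $K^b(\bar{\mathcal A})$ are Noetherian. Suppose $x^{c-1}$ kills all $x$-power torsion in $R'(A)$. Comparing boundary maps shows that the image of $R'(A/x^c)\to R'(A/x)$ lies in the image of $R'(A)$.

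Choose $c_1$ in this way for $A=\mathbb 1$, then $c_2$ for $A=\mathbb 1/x_1^{c_1}$, and so on. Then the image of $R'(K')\to R'(K)$ lies in the image of $R'(\mathbb 1)$. Since $\psi_\theta(x_\theta)=1$, it remains to lift a power of $s_0$ to $K'$.

*Step 3.* Let $Y=\bigsqcup_{\theta'\not\le\theta}X_{\theta'}$, and let $S$ be the reduced Čech complex
$$\cdots\to M(Y^2)\to M(Y)\to\mathbb 1 .$$
It is a connective idempotent algebra with $\pi_0S=\mathbb 1/\mathcal I_{\not\le\theta}$. By Lemma 2(d), Lemma 8 applies to $S\to\mathbb 1/\mathcal N_\theta$.

Every $\omega_{\theta'}$ kills $M(Y)$ or $K'$, so $M(Y)\otimes K'=0$ by Lemma 3. Hence $\mathbb 1\to K'$ extends to $S$. As $K'$ is bounded, it extends to some $S_{\le n}$. The composite $S_{\le n}\to K'\to\mathbb 1/\mathcal N_\theta$ is the canonical map, because it is determined on $\pi_0$, a quotient of $\mathbb 1$. By Lemma 8, a power of $s_0^2$ lifts to $S_{\le n}$, and therefore to $K'$. ∎

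### 5.3 The comparison map

For $\mathcal A_{D'}\supseteq\mathcal A_D$, consider the continuous comparison map [B1, DS]
$$c:\operatorname{Spc}K^b(\bar{\mathcal A}_{D'})\to\operatorname{Proj}^hR,\qquad\mathcal P\mapsto(s:\operatorname{cone}(s)\notin\mathcal P).$$
It lands in $\operatorname{Proj}^h$ by Proposition 5. Let $\operatorname{Ann}A\subseteq R$ be the ideal generated by the homogeneous $s$ with $s\otimes A=0$.

**Theorem 10.** We have $c(\operatorname{supp}A)=V(\operatorname{Ann}A)$. For $D'=D$ the map $c$ is a homeomorphism. Moreover, $\Psi_\theta$ identifies $\operatorname{Spec}^hH^*(W_\theta)$ with the subspace
$$Z_\theta=\{x_\theta\ne0,\ x_{\theta'}=0\text{ for }\theta'\not\le\theta\},$$
and the $Z_\theta$ partition $\operatorname{Proj}^hR$.

*Proof.* The first claim is a standard consequence of finite generation; compare [La]. The inclusion $\subseteq$ is clear.

Conversely, let $\mathfrak a=(f_1,\dots,f_m)\in V(\operatorname{Ann}A)$. The functor $R(-)_{\mathfrak a}$ is homological, and $R(A\otimes A^\vee)_{\mathfrak a}\neq0$. By Lemma 6 and Nakayama's lemma, this stays nonzero after coning off $f_1,\dots,f_m$. Hence the thick tensor ideal $\{B:R(B\otimes-)_{\mathfrak a}=0\}$ does not contain $A/(f_1,\dots,f_m)$. It does contain $\operatorname{cone}(s)$ for every homogeneous $s\notin\mathfrak a$. By rigidity it is radical, so it lies in a prime $\mathcal P$ not containing $A/(f_1,\dots,f_m)$. Then $\mathcal P\in\operatorname{supp}A$ and $c(\mathcal P)=\mathfrak a$.

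Now let $D'=D$. By Proposition 7, (T1) and (T3), every prime has the form
$$\{A:\operatorname{Ext}^*(\Psi_\theta A,\Psi_\theta A)_{\mathfrak q}=0\}.$$
These Ext modules are bigraded. So we may replace $\mathfrak q$ by the prime generated by its bihomogeneous elements. Thus both maps
$$\bigsqcup_\theta\operatorname{Spec}^hH^*(W_\theta)\to\operatorname{Spc}K^b(\bar{\mathcal A})\xrightarrow{\ c\ }\operatorname{Proj}^hR$$
are onto.

On the piece indexed by $\theta$, the composite is induced by $\psi_\theta$. It is a topological embedding by Proposition 9, and it lands in $Z_\theta$ by Proposition 5. The $Z_\theta$ are pairwise disjoint, so both maps are bijective. Since $c$ sends supports to closed sets, it is a homeomorphism. ∎

## 6. Mixed motives

Let $t:\mathcal K_D\to K^b(\bar{\mathcal A}_D)$ be the weight complex. Angle brackets denote thick tensor ideals.

**Proposition 11.**

(a) If $t(f)=0$, then $f$ is tensor nilpotent on every object of $\langle C\rangle$.

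(b) Let $T\in\mathcal K_D$ be the square of an invertible object, and let $s:tT\to\mathbb 1$. Suppose $A\in\langle B,C\rangle$ and $s\otimes tB=0$. Then for some $m\ge1$ there is a map $g:A\otimes T^{\otimes m}\to A$ that factors through an object of $\langle C\rangle$ and satisfies $t(g)=tA\otimes s^m$.

*Proof.* Each statement involves finitely many objects, maps and relations. By continuity of motives in the base field, we may assume that $k$ is the perfect closure of a finitely generated field.

*The object $C$ is bounded.* There are only finitely many $X_\theta$. So it suffices to show, for each $X=X_\theta$, that $\operatorname{Hom}(M(X)\{a\}[j],C)=0$ for $j\gg0$, uniformly in $a$. The coniveau spectral sequence reduces this to the same statement for the residue fields $F$ of $X$, uniformly in $F$.

By the norm residue theorem [Vo], $H^{m,n}(F)=H^m(F,\mu_p^{\otimes n})$ for $0\le m\le n$, and $H^{m,n}(F)=0$ otherwise. This group lies in degree $j=2n-m$. Multiplication by $\tau$ is injective, with cokernel in the range $0\le n-m\le p-2$.

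The numbers $\operatorname{cd}_pF(\sqrt{-1})$ are uniformly bounded. For odd $p$ this bounds $m$. For $p=2$ it makes $\rho$ bijective on Galois cohomology in large degrees. In both cases $j$ is bounded. It follows that every object of $\langle C\rangle$ is bounded.

(a) Let $\mathcal O=\mathbb 1/\mathcal N$. By (3), $f\otimes N=0$ for every $\mathcal O$-module $N$. Since $\mathcal N$ is nilpotent, a bounded object is a finite extension of $\mathcal O$-modules. So $f$ is tensor nilpotent on it.

(b) Let $\xi:J\to\mathbb 1$ be a large tensor power of the fibre map of $\mathbb 1\to B\otimes B^\vee$. Its cone $B'$ lies in $\langle B\rangle$. Since $A\in\langle B\rangle$ modulo $\langle C\rangle$, the map $A\otimes\xi$ vanishes modulo $\langle C\rangle$. So it factors as $A\otimes J\to Y\to A$ with $Y\in\langle C\rangle$.

Put $S=\mathbb 1_{\le n}$. We claim that for large $n$ the map $Y\otimes S\to Y\otimes\mathcal O$ lifts to $Y$. Indeed, its composite to the bounded object $\operatorname{cone}(Y\to Y\otimes\mathcal O)$ factors through $Y\otimes\mathbb 1_{>n}[1]$. This is highly connective, so the composite is zero.

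By Lemma 8, a power of $s$ lifts to a map $\tilde s$ with target $S$. The $S$-module $B'\otimes S[\tilde s^{-1}]$ vanishes after base change to $\mathcal O$, since $s$ is nilpotent on $tB'$. As $S$ is a finite extension of $\mathcal O$-modules, this $S$-module is zero. So a power of $\tilde s$ dies in $B'\otimes S$, and lifts to $J\otimes S$. Let $g$ be the composite
$$A\otimes T^{\otimes m}\to A\otimes J\otimes S\to Y\otimes S\to Y\to A.$$
Its composite with $A\to A\otimes\mathcal O$ is $A\otimes s^m$. By (3), this is the required property. ∎

**Theorem 12.** The map $\operatorname{Spc}(t)$ is a homeomorphism onto $Z\subseteq\operatorname{Spc}\mathcal K_D$.

*Proof.* We have $t(\tau)=t(\rho)=0$ for degree reasons, so the image lies in $Z$.

A morphism that vanishes in $\mathcal K_D/\langle C\rangle$ factors through an object of $\langle C\rangle$. By Proposition 11(a), the functor
$$\mathcal K_D\to K^b(\bar{\mathcal A}_D)\times\mathcal K_D/\langle C\rangle$$
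therefore detects tensor nilpotence. The spectrum of the second factor maps to $U$. By (T1), the image of $\operatorname{Spc}(t)$ is $Z$.

For homogeneous $s\in R_D$, apply Proposition 11(b) to $s^2$, with $A=C$ and $B=0$. The support of $\operatorname{cone}(g)$ pulls back to $V(s)$. By Theorem 10 these sets form a basis of closed sets. So $\operatorname{Spc}(t)$ is an embedding. ∎

**Proof of Theorem B(1) and of the bijection in Theorem A(1).** For one datum, combine Proposition 5, Lemma 6 and Theorems 10 and 12. For general $\mathcal K$, the limit formula follows from (T2).

By naturality in (T3), restriction from $\mathcal K_{D'}$ to $\mathcal K_D$ sends $\mathcal P(E,\mathfrak q)$ to $\mathcal P(E,\mathfrak q')$, where $\mathfrak q'$ is the preimage of $\mathfrak q$. So a point of $Z$ is a compatible family $(\theta_D,\mathfrak q_D)$.

Choose $E_D$ of index $\theta_D$. Let $E$ be an ultraproduct of the $E_D$, for an ultrafilter containing all tails of the directed family. Being $p$-special, and having a point on a given variety, are first-order conditions. Hence $E$ is $p$-special and has index $\theta_D$ for every $D$.

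Finally, $W_E=\varprojlim W_{E,D}$, and cohomology turns this limit into a colimit. So compatible families $(\mathfrak q_D)$ are the same as points of $\operatorname{Spec}^hH^*(W_E)$. ∎

**Closed points.** Each $\mathcal P(E,\mathfrak q)$ specialises to $\mathfrak m_E$. At finite level, let $\theta=\theta(E)$. For $\theta'<\theta$ the class $\psi_\theta(x_{\theta'})$ has positive degree. So every $x_{\theta'}$ with $\theta'\ne\theta$ vanishes at $\mathfrak m_E$. The closure of $\mathfrak m_E$ therefore lies in $Z_\theta$, where $\mathfrak m_E$ is a closed point. It is thus closed at every finite level, and hence in the limit. No point of $U$ is closed, by Theorem B(2), which we prove next.

## 7. Attaching the étale and real points

A spectral map $\phi$ satisfies *going-up* if $\phi(\overline{\{x\}})=\overline{\{\phi(x)\}}$ for all $x$. This property is stable under composition. By compactness of the constructible topology, it is also stable under filtered inverse limits, and it holds whenever $\phi$ sends supports to closed sets.

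**Lemma 13.** For an algebraic extension $F/k$, the map $\operatorname{Spc}\mathrm{DFM}(F)\to\operatorname{Spc}\mathcal K$ satisfies going-up.

*Proof.* First consider $\phi:\operatorname{Spc}\mathcal K_{D'}\to\operatorname{Spc}\mathcal K_D$ for $\mathcal K_D\subseteq\mathcal K_{D'}$. Let $B\in\mathcal K_{D'}$ and $U_B=U\cap\operatorname{supp}B$. By Theorems 10 and 12,
$$\phi(\operatorname{supp}B)=U_B\cup V(\operatorname{Ann}tB).$$

Since $U$ is the punctured Tate spectrum, there is a mixed Tate motive $A$ with support $Z\cup U_B$. Then $A\in\langle B,C\rangle$.

For homogeneous $s\in\operatorname{Ann}tB\subseteq R_D$, apply Proposition 11(b) to $s^2$ in $\mathcal K_{D'}$. The resulting map $g$ lies in the full subcategory $\mathcal K_D$. It vanishes on $U$, so $\operatorname{cone}(g)$ has support $U_B\cup V(s)$. Intersecting over $s$ shows that $\phi(\operatorname{supp}B)$ is closed. Passing to limits settles the case $F=k$.

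Let $k'/k$ be finite. By Weil restriction of groups, a flag variety over $k'$ is a variety of some datum over $k$. Hence $\mathrm{DFM}(k')$ is the category of modules in $\mathrm{DFM}(k)$ over the separable algebra $M(\operatorname{Spec}k')$, which has finite degree. Balmer's Going-Up Theorem [B3, §3] applies to it. Now pass to the limit over $k'\subseteq F$. ∎

**Lemma 14.** If $p=2$ and $F$ is real closed, then $\mathrm{DFM}(F)=\mathrm{DQM}(F)$.

*Proof.* We first show that, for a semisimple $F$-group $G$, the split rank of $G_E$ depends only on the level $s(E)$ of the extension $E/F$.

Use induction on $\dim G$. If $G$ is isotropic, pass to the centraliser of a maximal split torus. It is isogenous to the product of a smaller semisimple group and a torus split by $F(\sqrt{-1})$. So we are reduced to the compact simple groups.

A compact classical group is isogenous to the derived isometry group of the standard hermitian form over $F$, $F(\sqrt{-1})$ or the quaternions. In the last two cases it splits when the algebra does. Otherwise its rank is determined by the Witt index of the trace form. This form is a sum of squares, so its Witt index depends only on $s(E)$. Compact $G_2$ is split if $s(E)\le4$ and anisotropic otherwise.

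The compact groups $F_4\subset E_6\subset E_7\subset E_8$ arise by the Tits construction from the Euclidean Albert algebra $J$. Reduced Albert algebras are classified by their invariants $f_3$ and $f_5$. So if $s(E)\le16$, then $J_E\cong J'_E$, where $J'=H_3(\mathbb O;1,1,-1)$. The $F$-groups built from $J'$ are isotropic, and have been treated already.

If $s(E)>16$, all four groups stay anisotropic. Otherwise compact $E_8$ would become isotropic over $E$. Its Rost invariant is zero, so it would split [Ga, Proposition 12.1]. By Semenov's theorem [Se], this forces the sum of 32 squares to be hyperbolic over $E$, a contradiction. The claim is proved.

Now let $X$ be a flag variety of $G$ with no $F$-point. Then $F(X)$ has finite level $2^{n-1}$. So the quadric $Q_n$ defined by the sum of $2^n$ squares has a point over $F(X)$. The field $F(Q_n)$ embeds in a purely transcendental extension $E$ of $F(X)$, and both $F(Q_n)$ and $E$ have level $2^{n-1}$. By the claim, $G$ has the same rank, and hence the same Tits index, over these two fields. So $X$ has a point over $F(Q_n)$.

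The upper motive of $X$ is therefore that of $Q_n$. Since $G$ becomes inner over a quadratic extension, Karpenko's theorem [Ka] applies: every indecomposable summand of a flag motive is a twist of the upper motive of a flag variety over $F$ or $F(\sqrt{-1})$. All of these lie in $\mathrm{DQM}(F)$. ∎

**Proof of Theorem B(2) and (3).** By Lemma 13, the closures of $e$, $r_\alpha$ and $r'_\alpha$ are the images of the closures of the corresponding points over $\bar k$ and $k_\alpha$.

Over $\bar k$ all flag motives are Tate, and the spectrum is the Sierpiński space $\{e,\mathfrak m_{\bar k}\}$.

Over $k_\alpha$ we use Lemma 14 and the main theorem of [Sc]. In the notation there, $r_\alpha=\mathfrak p_{\infty,2}$ is the generic point. The point $r'_\alpha=\mathfrak p_{\infty,1}$ specialises only to $\mathfrak p_{\infty,0}$. The latter is the only point of $Z$ containing all Rost motives, so it is $\mathfrak m_{k_\alpha}$. This proves (2).

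The open set $U$ is quasi-compact. So a subset satisfying the conditions in (3) is pro-constructible and stable under specialisation, and hence closed. The converse is clear. ∎

## 8. Quadrics

**Proof of Theorem C.** Consider the data with $L$ multiquadratic and
$$G=R_{L/k}\mathrm{PGL}_2\times\textstyle\prod_j\mathrm{PGO}^+(q_j).$$
Call the quadrics of the $q_j$, together with the spectra of the quadratic subfields of $L$, the *quadrics of $D$*. We check that they generate $\mathcal A_D$ under sums, summands, twists and tensor products.

Let $\mathrm{Fl}_i$ be the variety of isotropic flags of dimensions $1,\dots,i$ for a form with quadric $Q$. Let $\mathcal V$ be its tautological bundle of rank $i$. Stratify $\mathrm{Fl}_i\times Q$ according to whether the line lies in $\mathcal V$, in $\mathcal V^\perp\setminus\mathcal V$, or outside $\mathcal V^\perp$. This exhibits $M(\mathrm{Fl}_{i+1})\{i\}$ as a summand of $M(\mathrm{Fl}_i\times Q)$.

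The projective bundle theorem now handles all varieties of isotropic flags. The factor $R_{L/k}\mathrm{PGL}_2$ contributes only affine cells over subfields of $L$. Apart from this factor, each $X_{I,H}$ is a component of a product of $\operatorname{Spec}L^H$ with varieties of isotropic flags. This proves generation, and shows that $\mathrm{DQM}(k)=\bigcup\mathcal K_D$.

The index $\theta(E)$ carries the same information as the Witt indices over $E$ of the quadrics of $D$. By Springer's theorem, every extension of $k$ has the same Witt index function as its $2$-special closure. This identifies the splitting types.

Let $Q$ be a quadric of $D$, defined by a form $q$ of dimension $n$ with Witt index $i$ over $E$. Then $\omega_E(M(Q))$ has the basis
$$h^0,\dots,h^{i-1},\quad l_0,\dots,l_{i-1},$$
where $h$ is the hyperplane class and $l_a$ is the class of a linear subspace of dimension $a$.

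The group $W=W_{E,D}$ fixes the classes $h^b$ and the linear forms $\deg(h^b\cdot-)$, since these are defined over $k$. The common kernel of these forms is the span of the $h^b$. So, when $i>0$, we can define functions $e_m(q)$ on $W$ by
$$g\,l_{i-1}=l_{i-1}+\sum_{m=n-2i}^{n-i-1}e_m(q)(g)\,h^{\,n-i-1-m}.$$
They are additive. They determine the action of $g$ on $\omega_E(M(Q))$, because $g$ commutes with multiplication by $h$.

Since the quadrics generate $\mathcal A_D$, the $e_m(q)$ embed $W$ in a power of $\mathbb G_a$. So $W$ is commutative and killed by Verschiebung. Its Cartier dual has height at most one and Lie algebra $V=\operatorname{Hom}(W,\mathbb G_a)$. Hence the group algebra of $W$ is $\mathbb F_2[y_1,\dots,y_r]/(y_j^2)$ with $r=\dim V$, and $H^*(W)=\operatorname{Sym}V$.

Moreover, $\mathcal O(W)$ is the restricted enveloping algebra of $V$, and it is generated by the $e_m(q)$. So their $2^j$-th powers span $V$. Take the colimit over $D$ and apply Theorem A. ∎

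**Example.** Let $q$ be a generic form of dimension $2n+1$, and take $L=k$. No nonzero class of positive codimension on its split maximal orthogonal Grassmannian is rational modulo 2 [V1]. Theorem A(2) gives
$$\mathcal O(W_{\bar k})=\mathbb F_2[e_1,\dots,e_n]/(e_i^2-e_{2i}),\qquad e_i=0\text{ for }i>n.$$
So $V$ has a basis $v_1,\dots,v_n$ of weights $1,\dots,n$, and $Z$ contains $\operatorname{Spec}^h\mathbb F_2[v_1,\dots,v_n]$. There are $n+1$ indices, so $\operatorname{Proj}R_D$ is finite over $\mathbb P^n$. Hence $Z$ has Krull dimension exactly $n$.

For $n\ge3$, the bihomogeneous primes minimal over $f(v_1v_3,v_2^2)$, as $f$ runs over the irreducible binary forms, are infinite in number. Thus the tensor category generated by one quadric of dimension five already has infinitely many prime ideals. Over a real closed field, by contrast, $Z$ has dimension one [Sc], so every $V_\sigma$ has dimension at most one.
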